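\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\g}{\mathfrak{g}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Representations of anisotropic groups]{On linear representations of anisotropic groups over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple simply connected group over a large field $k$. We do not require $G$ to be isotropic, but we assume that it has a $k$-subgroup of inner type $A$. In characteristic zero, we prove that every finite-dimensional representation of the abstract group $G(k)$ has a standard description on a Zariski-dense normal subgroup. This is an anisotropic form of the conjecture of Borel and Tits. In characteristic different from $2$ and $3$, we prove that every Zariski-dense embedding of $G(k)$ in an adjoint simple group comes from a field embedding and an isogeny. The assumption on $G$ is automatic in types $B_n$, $C_n$ and $G_2$. It is automatic in all types, including $E_8$, if $k$ is $p$-adic or if its absolute Galois group is pro-$\ell$ for a prime $\ell\neq\chr k$.
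\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{S:I}

Let $G$ be an absolutely almost simple simply connected group over an infinite field $k$, and let $K$ be an algebraically closed field. Given a commutative finite-dimensional $K$-algebra $B$ and a ring homomorphism $f\colon k\to B$, we regard $G(B)$ as an algebraic $K$-group and write $f_*\colon G(k)\to G(B)$ for the induced map. A representation of $G(k)$ has a \emph{standard description} if it is of the form $\sigma\circ f_*$, with $\sigma$ a morphism of algebraic groups.

Suppose that $G$ is $k$-isotropic. Borel and Tits proved that a homomorphism to an adjoint simple group which has dense image on the subgroup $G(k)^+$ is standard, with $B=K$ (\cite{BT}, Theorem A). They conjectured a standard description for arbitrary targets (\cite{BT}, 8.19). After work of Lifschitz and A.~Rapinchuk \cite{LR}, I.~Rapinchuk \cite{R1} proved the conjecture for split groups of rank $\geq 2$ in characteristic zero. Further isotropic cases are treated in \cite{R2}, \cite{BR} and \cite{RR}. All of these arguments recover the ring from unipotent subgroups.

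An anisotropic group has no such subgroups, and much less is known about it; see \cite{T1} for the early history. The classical result is the continuity theorem of Cartan \cite{Ca} and van der Waerden \cite{vdW} for compact Lie groups. Weisfeiler studied homomorphisms of anisotropic groups over real closed fields \cite{W1} (see also \cite{PPS}), and isomorphisms of groups split by a quadratic extension \cite{W2}. Chatterjee \cite{Ch} showed that a homomorphism from $SL_1(D)$ over an $\ell$-adic field to a linear group over a $p$-adic field, $p\neq\ell$, has finite image. The aim of this paper is to obtain both the theorem and the conjecture of Borel and Tits for a wide class of anisotropic groups, with no restriction on the degree of a splitting field.

Recall that $k$ is \emph{large} if it is existentially closed in $k((t))$ (see \cite{Pop}). Henselian, real closed and pseudo algebraically closed fields are large. So is every field whose absolute Galois group is a pro-$\ell$ group (\cite{CT}, \cite{J}). We replace isotropy by the following condition on $G$:

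\vskip2mm
\noindent (A)\ \ \parbox[t]{11.5cm}{There are a finite separable extension $L/k$, a central simple $L$-algebra $D$ of degree $m\geq2$ with $m\in k^\times$, and a $k$-homomorphism $\iota\colon R_{L/k}(SL_1(D))\to G$ with injective differential.}
\vskip2mm

\noindent The algebra $D$ may be a division algebra.

\vskip2mm
\noindent{\bf Main Theorem.} {\it Let $k$ be a large field of characteristic $\neq2,3$, let $G$ be an absolutely almost simple simply connected $k$-group satisfying {\rm (A)}, and let $K$ be an algebraically closed field.

\vskip1mm
\noindent{\rm (1)} Let $H$ be an adjoint simple $K$-group and $\rho\colon G(k)\to H(K)$ a homomorphism with Zariski-dense image and central kernel. Then $\rho=\sigma\circ f_*$ for a field embedding $f\colon k\to K$ and a central isogeny $\sigma\colon G\times_{k,f}K\to H$.

\vskip1mm
\noindent{\rm (2)} Let $\chr k=0$, and let $\rho\colon G(k)\to GL_n(K)$ be any representation. Then there are a commutative finite-dimensional $K$-algebra $B$ (possibly zero), a ring homomorphism $f\colon k\to B$ with Zariski-dense image, and a morphism $\sigma\colon G(B)\to GL_n(K)$ such that
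$$
\rho(g)=\sigma(f_*(g))\,\chi(g)\qquad\text{for all } g\in G(k).
$$
Here $\chi$ is a representation of $G(k)$ that commutes with the image of $\sigma$ and has Zariski-dense kernel.}
\vskip2mm

Thus, in (2), $\rho$ is standard on a Zariski-dense normal subgroup, and on all of $G(k)$ if this group has no proper noncentral normal subgroups. In general $\chi$ cannot be omitted. For instance, $SL_1(D)$ is profinite when $D$ is a $p$-adic division algebra, so it has many finite quotients.

Condition (A) holds in types $B_n$, $C_n$ and $G_2$, for spinor groups of quadratic forms, and for special unitary groups of rank $\geq2$ hermitian forms over division algebras with an involution of the second kind. It also holds for every $G$ having a maximal torus that splits over a Galois extension of $\ell$-power degree, $\ell\neq\chr k$ (Proposition \ref{P:A}). This gives two statements with no hypothesis on the group.

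\vskip2mm
\noindent{\bf Corollary A.} {\it Let $k$ be a field of characteristic $\neq2,3,\ell$ whose absolute Galois group is a pro-$\ell$ group. Then the conclusions of the Main Theorem hold for every absolutely almost simple simply connected $k$-group.}

\vskip2mm
\noindent{\bf Corollary B.} {\it Let $G$ be any absolutely almost simple simply connected group over a finite extension $k$ of $\mathbb{Q}_p$. Then every abstract representation $\Gamma\to GL_n(K)$ of an open subgroup $\Gamma\subset G(k)$ is standard on a smaller open subgroup.}
\vskip2mm

Real closed fields are a special case of Corollary A with $\ell=2$. With $\ell=3$ and $\ell=5$, it applies to anisotropic groups of exceptional type that remain anisotropic over every quadratic extension. We do not settle the anisotropic problem in general: we have not been able to remove largeness or condition (A) (see Remark \ref{R:limits}).

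Our substitute for the Steinberg relations is the identity
\begin{equation}\label{E:id}
(1+sa)(c-a)^{-1}(1+sc)=(1+sc)(c-a)^{-1}(1+sa),
\end{equation}
for $a,c\in D$ and central $s$. We show that, modulo the center, it makes $\rho(1+sc)$ a constructible function of $\rho(1+sa)$. It follows that affine substitutions in $s$ act by constructible maps of bounded complexity, and a ring can be extracted from this action. The idea of attaching an algebraic ring to a representation is due to Kassabov and Sapir \cite{KS} and was developed in \cite{R1}. Our construction of the ring also draws on the methods of Weil, Zilber and Hrushovski for recognizing groups and fields (see \cite{Po}). The use of conjugates of one curve to fill a neighborhood of the identity goes back to \cite{vdW}.

In \S\ref{S:CR} we construct a ring from an action of the affine group, and in \S\ref{S:D} we obtain such an action from \eqref{E:id}. In \S\ref{S:O} we prove the standard description on an open subgroup over a henselian field. In \S\ref{S:R} we deduce the Main Theorem by embedding $k((t))$ in an ultrapower of $k$. Condition (A) and the applications are discussed in \S\ref{S:A}.

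\vskip2mm
\noindent{\bf Notations and conventions.} Varieties over $K$ are identified with their sets of $K$-points, and $[x,y]=xyx^{-1}y^{-1}$. Valuations are nontrivial Krull valuations. A \emph{ball} in a valued field $F$ is a nonzero proper ideal of the valuation ring. For sets of $F$-points, ``open'' refers to the valuation topology, while ``dense'' and ``closure'' always refer to the Zariski topology.

If $F$ is henselian, a morphism of smooth $F$-varieties that is smooth at an $F$-point maps neighborhoods of that point onto neighborhoods of its image (\cite{GGM}, \S3.1). Consequently, open subgroups of a connected linear $F$-group are dense. They form a basis of neighborhoods of $1$. Let $\rho$ be a homomorphism from such an open subgroup to an algebraic $K$-group. By noetherianity, there is a smallest one among the closures of the images of open subgroups. We call it the \emph{local closure} of $\rho$.

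\section{On constructible rings}\label{S:CR}

By a \emph{constructible set} we mean the quotient of a constructible subset of some $K^q$ by a constructible equivalence relation. A map is constructible if its graph is. A constructible set has a dimension and a degree (the number of components of top dimension). Both are preserved by constructible bijections, and the dimension is a constructible function in families.

A family of sets or maps is \emph{bounded} if its members all occur among the fibers of a single constructible set. The closures of the members of a bounded family of subsets of $K^q$ are defined by equations of bounded degree. We use the following two facts (\cite{Po}, Theorems 4.13 and 4.15, together with elimination of imaginaries):

\vskip1mm
\noindent(C1) A constructible group is constructibly isomorphic to an algebraic group.

\noindent(C2) An infinite constructible field is isomorphic to $K$.
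\vskip1mm

Constructible rings will be commutative and unital, and we allow the zero ring. Such a ring is \emph{connected} if its additive group is. The first lemma is close to results of \cite{R1}, \S2.

\begin{lemma}\label{L:ring}
Let $B$ be a connected constructible ring. Then $B$ is artinian and its residue fields are isomorphic to $K$. If $\chr K=0$, then $B$ is constructibly isomorphic to a finite-dimensional $K$-algebra.
\end{lemma}
\begin{proof}
A finitely generated ideal is the image of some $B^r$ under a constructible homomorphism, so it is closed and connected. Every ideal coincides with a finitely generated subideal of maximal dimension. Hence all ideals are closed and $B$ is artinian. A residue field is connected and nonzero, hence infinite, and (C2) applies.

In characteristic zero, the multiplication is regular on a dense open subset of $B\times B$. The formula
$$xy=(x+u)(y+v)-u(y+v)-(x+u)v+uv,$$
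with $(u,v)$ in general position, shows that it is regular everywhere. In this characteristic, a connected algebraic ring with identity is affine and comes from a $K$-algebra (\cite{R1}, Theorem 2.21 and Proposition 2.14).
\end{proof}

Let $F$ be a field and $f\colon F\to B$ a homomorphism to a connected constructible ring. By the lemma, $B=0$ unless $\chr F=\chr K$. For an affine $F$-variety $X$, the set $X(B)$ is constructible.

\begin{lemma}\label{L:GB}
{\rm (i)} An \'etale morphism $W\to X$ of affine $F$-varieties induces a map $W(B)\to X(B)$ with finite fibers.

\noindent{\rm (ii)} If $G$ is a semisimple simply connected $F$-group, then $G(B)$ is a connected constructible group of dimension at most $\dim G\cdot\dim B$.
\end{lemma}
\begin{proof}
We may assume that $B$ is local. It is then artinian with algebraically closed residue field. An \'etale $B$-algebra is a finite product of copies of $B$, which proves (i). Furthermore, $G$ splits over $B$. So $G(B)$ is generated by its root subgroups \cite{M}, which are isomorphic to $(B,+)$ and hence connected. Finally, $G(B)$ is covered by the Weyl group translates of the big cell, which is a product of $\dim G$ sets, each equal to $B$ or $B^\times$.
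\end{proof}

\begin{defn}
Let $F$ be a valued field. A \emph{dense pair} $(B,f)$ consists of a connected constructible ring $B$ and a homomorphism $f\colon F\to B$ such that $f(J)$ is dense in $B$ for every ball $J$. A map $\theta\colon J\to K^q$ is \emph{algebraic over $f$} if all the points $(f(s),\theta(s))$, $s\in J$, lie in a constructible subset of $B\times K^q$ that has finite fibers over $B$.
\end{defn}

For a ball $I$, let $\Lambda_I$ be the group of transformations $s\mapsto\alpha s+\beta$ of $I$, with $\alpha\in1+I$ and $\beta\in I$.

\begin{prop}\label{P:ring}
Let $\theta\colon I\to K^q$ be a map. Suppose there is a bounded family of constructible maps $\Phi_\gamma\colon K^q\to K^q$, $\gamma\in\Lambda_I$, such that
$$
\theta(\gamma s)=\Phi_\gamma(\theta(s))\qquad\text{for all } s\in I.
$$
Then there are a dense pair $(B,f)$ and a ball $J\subset I$ such that $\theta\vert_J$ is algebraic over $f$.
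\end{prop}
\begin{proof}
{\sc Step 1: an algebraic group.} Let $Y$ be the closure of $\theta(I)$. Call a constructible subset of $Y$ \emph{negligible} if its dimension is less than $\dim Y$. A constructible subset of $Y$ that contains $\theta(I)$ has negligible complement.

Consider pairs $(\Phi,\Phi')$ of constructible self-maps of $K^q$ such that, outside a negligible set, both send $Y$ into $Y$ and both $\Phi\Phi'$ and $\Phi'\Phi$ are the identity on $Y$. Identify two pairs if their first components agree on $Y$ outside a negligible set. The classes form a group $\mathcal G$ under composition. The relations $\Phi_\gamma\Phi_{\gamma'}=\Phi_{\gamma\gamma'}$ and $\Phi_1=\mathrm{id}$ hold on $\theta(I)$, so $\gamma\mapsto(\Phi_\gamma,\Phi_{\gamma^{-1}})$ defines a homomorphism $\Psi\colon\Lambda_I\to\mathcal G$.

Both the condition on a pair and the identification of pairs are constructible in families. So the classes of the members of a constructible family of pairs form a constructible set, which we call a constructible subset of $\mathcal G$. By boundedness, $\Psi(\Lambda_I)$ lies in such a subset $Z$. Choose $Z$ of minimal dimension and, subject to this, of minimal degree. For $\gamma\in\Lambda_I$, the set $Z\cap\Psi(\gamma)Z$ contains $\Psi(\Lambda_I)$, so it has the same dimension and degree as $Z$. Therefore $\Psi(\Lambda_I)$ lies in the subgroup
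$$
\mathcal A=\{g\in\mathcal G\mid\dim(Z\,\triangle\,gZ)<\dim Z\},
$$
where $\triangle$ denotes symmetric difference. This subgroup is a constructible subset of $ZZ^{-1}$. By (C1), we may regard it as an algebraic group.

\vskip1mm
{\sc Step 2: recovering $\theta$.} Let $\tau_s$ be translation by $s\in I$, and put $\psi(s)=\Psi(\tau_s)$. Choose a constructible family $(\Phi^p)_{p\in P}$ of representatives of the elements of $\mathcal A$. Replacing $P$ by a constructible subset, we may assume that the surjection $P\to\mathcal A$ has finite fibers. For each $s$, pick $p(s)\in P$ above $\psi(s)$. The sets
$$
E_s=\{y\in Y\mid\Phi_{\tau_s}(y)\neq\Phi^{p(s)}(y)\}
$$
are negligible and form a bounded family. Hence there is an integer $e$ such that each $E_s$ is annihilated by a polynomial of degree $\leq e$ that does not vanish identically on $Y$.

By linear algebra, there are $s_1,\dots,s_r\in I$ such that any polynomial of degree $\leq e$ vanishing at all the $\theta(s_j)$ vanishes on $\theta(I)$, hence on $Y$. So for every $s\in I$ there is a $j$ with $\theta(s_j)\notin E_s$, and then
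$$
\theta(s)=\Phi_{\tau_{-s_j}}\bigl(\theta(s+s_j)\bigr)=\Phi_{\tau_{-s_j}}\bigl(\Phi^{p(s)}(\theta(s_j))\bigr).
$$
It follows that all the points $(\psi(s),\theta(s))$ lie in a constructible subset of $\mathcal A\times K^q$ with finite fibers over $\mathcal A$.

\vskip1mm
{\sc Step 3: the ring.} Choose a ball $J\subset I$ for which the closure $A$ of $\psi(J)$ is minimal. Then $A$ is a commutative group, which we write additively, and $\psi(J')$ is dense in $A$ for every ball $J'\subset J$.

For $\varepsilon\in I$, let $\delta_\varepsilon\in\mathcal A$ be the image of the dilation $s\mapsto(1+\varepsilon)s$. The closure $\mathcal C$ of the group formed by the $\delta_\varepsilon$ is commutative and acts on $A$ by conjugation. Let $B$ be the commutative ring of endomorphisms of $A$ generated by this action, and put $u(\varepsilon)=\delta_\varepsilon-1\in B$. Then
$$
u(\varepsilon)\psi(s)=\psi(\varepsilon s)\qquad(\varepsilon\in I,\ s\in J).
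$$
By density, $u\colon I\to B$ is additive and multiplicative. For $\varepsilon\neq0$, the endomorphism $u(\varepsilon)$ is surjective, because its image is closed and contains $\psi(\varepsilon J)$. Since $I$ is infinite, some $u(\varepsilon)$ with $\varepsilon\neq0$ induces zero on the finite group $A/A^\circ$. Hence $A$ is connected.

Fix a nonzero $s_0\in J$ and put $v=\psi(s_0)$. The set $u(I)v=\psi(s_0I)$ is dense in $A$. As $B$ is commutative, the map $B\to A$, $b\mapsto bv$, is injective. The orbit $\mathcal Cv$ is constructible and contains $v+u(I)v$, so it contains a dense open subset of $A$. Thus every element of $A$ has the form $gv-g'v$ with $g,g'\in\mathcal C$. So $b\mapsto bv$ is bijective, and we use it to identify $B$ with $A$. The product of $gv-g'v$ and $y$ is then $gy-g'y$, which shows that $B$ is a connected constructible ring.

For $\varepsilon\neq0$, the surjectivity of $u(\varepsilon)$ now says that it is a unit of $B$. So $u$ extends to a homomorphism $f\colon F\to B$. For $s\in J$, we have $f(s)=\psi(s_0s)=f(s_0)\psi(s)$. Hence $(B,f)$ is a dense pair and $\psi(s)=f(s_0)^{-1}f(s)$ on $J$. Step 2 completes the proof.
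\end{proof}

\section{A ring associated to a representation of $D^\times$}\label{S:D}

In this section, $F$ is a henselian field, $L/F$ is a finite separable extension, and $D$ is a central simple $L$-algebra of degree $m\geq2$. Let $U\subset D^\times$ be an open subgroup and $\rho\colon U\to GL_n(K)$ a representation with local closure $H$. Shrinking $U$, we assume that $\rho(U)\subset H$. Then every open subgroup of $U$ has dense image in $H$. We embed the affine group $\bar H=H/Z(H)$ in some $K^q$. For $a\in D$ and $1+sa\in U$, we write $\theta_a(s)$ for the image of $\rho(1+sa)$ in $\bar H$.

Call a pair $(c,x)\in D\times D^\times$ \emph{generic} if $c$ has $m$ distinct eigenvalues and the elements $c^ixc^jx^{-1}c^l$, $0\leq i,j,l<m$, span $D$ over $L$. This is a Zariski-open condition. Over an algebraic closure, it is satisfied when $c$ is diagonal with distinct entries and neither $x$ nor $x^{-1}$ has a zero entry.

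\begin{lemma}\label{L:open}
If $(c,x)$ is generic and $x\in U$, then the subgroup $P$ generated by $U\cap L[c]$ and $x$ is open.
\end{lemma}
\begin{proof}
Let $\mathfrak l$ be the sum of the subspaces $pL[c]p^{-1}$, $p\in P$. It contains $L[c]$. By the density of $U\cap L[c]$, it is stable under conjugation by the maximal torus $L[c]^\times$. Over an algebraic closure, it is therefore the sum of the diagonal algebra and some root spaces. So $\mathfrak l$ is an $L[c]$-bimodule. It contains $xL[c]x^{-1}$, hence equals $D$.

Choose $p_1,\dots,p_r\in P$ with $\sum p_iL[c]p_i^{-1}=D$. The map $(t_i)\mapsto\prod p_it_ip_i^{-1}$ from $(L[c]^\times)^r$ to $D^\times$ is smooth at the identity. So the image of $(U\cap L[c])^r$ is a neighborhood of $1$, and it is contained in $P$.
\end{proof}

\begin{thm}\label{T:D}
There are a noncentral element $a_0\in D$, a dense pair $(B,f)$ for $F$, and a ball $J\subset F$ such that $\theta_{a_0}\vert_J$ is algebraic over $f$.
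\end{thm}
\begin{proof}
For $(a,c,s)\in D\times D\times F$ with $w=c-a$ invertible, put
$$
x=(1+sa)w^{-1},\qquad y=(1+sc)w^{-1}.
$$
Then $y=x+s$, so $x$ and $y$ commute; this is \eqref{E:id}. Call $(a,c,s)$ \emph{good} if $w$, $1+sa$ and $1+sc$ lie in $U$ and the pairs $(c,x)$ and $(a,y)$ are generic. The good triples form an open set. For $s=0$, each genericity condition defines a nonempty Zariski-open set of pairs $(a,w)$. Since $D\times U$ is dense, there is a good triple $(a_0,c_0,0)$.

For $a,c$ with $w\in U$, let $V(a,c)$ be the set of $(\xi,\eta)\in H\times H$ satisfying the following conditions:

\vskip1mm
\noindent(a) $\xi$ centralizes $\rho(U\cap L[a])$ and $\eta$ centralizes $\rho(U\cap L[c])$;

\noindent(b) $\xi\rho(w)^{-1}$ commutes with $\eta\rho(w)^{-1}$.
\vskip1mm

\noindent The centralizer of a set of $n\times n$ matrices is the centralizer of at most $n^2$ of them. So the sets $V(a,c)$ form a bounded family. They are invariant under $Z(H)\times Z(H)$, and we denote their images in $\bar H\times\bar H$ by $\bar V(a,c)$.

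Let $(a,c,s)$ be good, and put $\xi=\rho(1+sa)$ and $\eta=\rho(1+sc)$. Then $(\xi,\eta)\in V(a,c)$, because $x$ and $y$ commute. Suppose that also $(\xi,\eta')\in V(a,c)$. By (b), both $\eta\rho(w)^{-1}$ and $\eta'\rho(w)^{-1}$ commute with $\rho(x)$, and hence so does $\eta'\eta^{-1}$. By (a), $\eta'\eta^{-1}$ also centralizes $\rho(U\cap L[c])$. By Lemma \ref{L:open}, it centralizes the image of an open subgroup, so it lies in $Z(H)$. Thus $\theta_c(s)$ is the only point of $\bar V(a,c)$ over $\theta_a(s)$. The same argument, applied to the generic pair $(a,y)$, shows that $\theta_a(s)$ is the only point over $\theta_c(s)$.

Define $\Phi_{a,c}\colon K^q\to K^q$ by sending a point over which the first projection of $\bar V(a,c)$ has a one-point fiber to that point of the fiber, and sending all other points to $0$. Define $\Phi'_{a,c}$ in the same way from the second projection. These are bounded families of constructible maps, and for all good triples we have
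\begin{equation}\label{E:det}
\theta_c(s)=\Phi_{a,c}(\theta_a(s)),\qquad\theta_a(s)=\Phi'_{a,c}(\theta_c(s)).
\end{equation}

Now let $I$ be a small ball in $F$, and let $\gamma\colon s\mapsto\alpha s+\beta$ be an element of $\Lambda_I$. Put $a=\alpha a_0(1+\beta a_0)^{-1}$. Then
$$
1+(\gamma s)a_0=(1+\beta a_0)(1+sa).
$$
If $I$ is small enough, the triples $(a_0,c_0,s)$ and $(a,c_0,s)$ are good for all $\gamma\in\Lambda_I$ and $s\in I$. So \eqref{E:det} gives
$$
\theta_{a_0}(\gamma s)=\theta_{a_0}(\beta)\cdot\Phi'_{a,c_0}\bigl(\Phi_{a_0,c_0}(\theta_{a_0}(s))\bigr).
$$
The left translations of $\bar H$ also form a bounded family, and so Proposition \ref{P:ring} applies.
\end{proof}

\section{Passage to an open subgroup}\label{S:O}

Throughout this section, $F$ is a henselian field of characteristic $\neq2,3$, and $G$ is an absolutely almost simple simply connected $F$-group satisfying (A). We let $\g$ be its Lie algebra and $N=\dim G$. We fix an open subgroup $\Gamma\subset G(F)$ and a representation $\rho\colon\Gamma\to GL_n(K)$.

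\begin{prop}\label{P:graph}
There is a dense pair $(B,f)$ such that the local closure $\tilde H$ of
$$(f_*,\rho)\colon\Gamma\to G(B)\times GL_n(K)$$
projects onto $G(B)$ with finite kernel.
\end{prop}
\begin{proof}
Let $L$, $D$, $m$ and $\iota$ be as in (A). Since $m$ is invertible, the $m$-th power map is a topological isomorphism between two open subgroups of $L^\times$. Using its inverse, we define on a small open subgroup $U\subset D^\times$ a continuous homomorphism
$$
\pi\colon U\to SL_1(D),\qquad\pi(d)=d\cdot\Nrd(d)^{-1/m}.
$$
It fixes the elements of reduced norm $1$, and we may assume that $\iota\pi(U)\subset\Gamma$. Apply Theorem \ref{T:D} to $\rho'=\rho\iota\pi$, shrinking $U$ as in \S\ref{S:D}. We obtain $a_0$, $(B,f)$ and $J$.

Choose $b\in U$ not commuting with $a_0$, and put
$$
c(s)=\iota([1+sa_0,b]).
$$
This is an $F$-morphism from a Zariski neighborhood of $0$ in the affine line to $G$, with $c(0)=1$. For small $s$, we have $\rho(c(s))=[\rho'(1+sa_0),\rho'(b)]$. A commutator is unchanged when its first entry is multiplied by a central element, so this is a constructible function of $\theta_{a_0}(s)$. Hence, after shrinking $J$, the map $s\mapsto\rho(c(s))$ on $J$ is algebraic over $f$.

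The element $a_0-ba_0b^{-1}$ is nonzero and has reduced trace zero. As $m$ is invertible, it is not central in the Lie algebra of $SL_1(D)$. So its image $c'(0)$ under $d\iota$ is not central in $\g$. In characteristic $\neq2,3$, every proper $G$-submodule of $\g$ is central \cite{Hi}. Since $\Gamma$ is dense, there are $g_1,\dots,g_N\in\Gamma$ such that the vectors $\Ad(g_i)c'(0)$ form a basis of $\g$. Then
$$
\mu(s_1,\dots,s_N)=\prod_{i=1}^Ng_i\,c(s_i)\,g_i^{-1}
$$
is \'etale on an affine Zariski neighborhood $W$ of $0$ in $\mathbb A^N$. We shrink $J$ so that $J^N\subset W(F)$.

For $s\in J^N$, we have
$$
f_*(\mu(s))=\mu(f(s_1),\dots,f(s_N)),\qquad\rho(\mu(s))=\prod_i\rho(g_i)\rho(c(s_i))\rho(g_i)^{-1}.
$$
Each pair $(f(s_i),\rho(c(s_i)))$ lies in a fixed constructible set of dimension at most $\dim B$. So the image of $\mu(J^N)$ under $(f_*,\rho)$ lies in a constructible set of dimension at most $N\dim B$. Since $F$ is henselian, $\mu(J^N)$ contains an open subgroup. Therefore
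$$
\dim\tilde H\leq N\dim B.
$$

On the other hand, the projection of $\tilde H$ to $G(B)$ is a constructible subgroup containing $\mu(f(J')^N)$ for some ball $J'$. Its preimage in $W(B)\subset B^N$ contains the dense set $f(J')^N$, so it has dimension $N\dim B$. By Lemma \ref{L:GB}(i), the projection has dimension at least $N\dim B$. By Lemma \ref{L:GB}(ii), it is all of $G(B)$. Comparing dimensions, we see that the kernel is finite.
\end{proof}

\begin{thm}\label{T:hens}
{\rm (1)} Suppose that $\rho$ takes values in an adjoint simple group $H$ and that its local closure is $H$. Then $\rho=\sigma\circ f_*$ on an open subgroup, for a field embedding $f\colon F\to K$ and a central isogeny $\sigma\colon G\times_{F,f}K\to H$.

\noindent{\rm (2)} Suppose that $\chr F=0$. Then there are a commutative finite-dimensional $K$-algebra $B$, a homomorphism $f\colon F\to B$ and a morphism $\sigma\colon G(B)\to GL_n(K)$ such that $\rho=\sigma\circ f_*$ on an open subgroup. Moreover, $f_*$ maps every open subgroup onto a dense subgroup of $G(B)$.
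\end{thm}
\begin{proof}
(1) The group $\tilde H$ of Proposition \ref{P:graph} projects onto $H$. The kernel of $\tilde H\to G(B)$ is thus a finite normal subgroup of $H$, hence trivial. So $\tilde H$ is the graph of a surjective homomorphism $G(B)\to H(K)$.

Let $K_1,\dots,K_r$ be the residue fields of $B$; they are algebraically closed by Lemma \ref{L:ring}. The map $G(B)\to\prod G(K_i)$ is surjective with nilpotent kernel. Since $H(K)$ is a nonabelian simple group, our homomorphism factors through a single $G(K_i)$. By \cite{BT}, Theorem A, applied to the split group $G$ over $K_i$, it is the composition of the map induced by an embedding $K_i\to K$ and a special isogeny. In characteristic $\neq2,3$, special isogenies are central. We take for $f$ the composition $F\to K_i\to K$.

(2) Let $e=[\tilde H:\tilde H^\circ]$. The $e$-th power map of $G$ is \'etale at $1$, so the $e$-th powers of the elements of any open subgroup fill a neighborhood of $1$. Hence some open subgroup maps into $\tilde H^\circ$, and $\tilde H$ is connected.

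If $B=0$, it follows that $\tilde H$ is trivial. Otherwise $\chr K=0$, and $B$ is a finite-dimensional $K$-algebra by Lemma \ref{L:ring}. The group $G(B)$ is then the semidirect product of a unipotent group and a simply connected semisimple group (cf.\ \cite{R1}, Proposition 6.5). In characteristic zero, every isogeny from a connected group onto such a group is an isomorphism. So $\tilde H$ is the graph of a morphism $\sigma$. The last assertion holds because $\tilde H$ projects onto $G(B)$.
\end{proof}

\section{Rationality}\label{S:R}

We now prove the Main Theorem. Theorem \ref{T:hens} will give a standard description over an extension of $K$, and the following elementary lemma will allow us to descend it. Recall that $G(k)$ is dense in $G$ for every infinite field $k$.

\begin{lemma}\label{L:trace}
Let $G$ be an absolutely almost simple group over an infinite field $k$ of characteristic $\neq2$. Then the elements $\tr\Ad g$, $g\in G(k)$, generate the field $k$.
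\end{lemma}
\begin{proof}
Let $k_0$ be the subfield they generate, and let $T$ be a maximal $k$-torus. On $T$, the function $\tr\Ad$ is a constant plus the sum of the roots. No root is divisible by $\chr k$ in the character group, so this function has nonzero differential. The torus $T$ is the quotient of a quasi-trivial torus by a subtorus. Restricting to a suitable line in the quasi-trivial torus, we obtain $r\in k(X)$ with $r'\neq0$ and $r(t)\in k_0$ for almost all $t\in k$.

In particular $k_0$ is infinite, and $r\in k_0(X)$ by interpolation. Almost every $t\in k$ is a simple root of the equation $r(X)=r(t)$, so $k/k_0$ is separable algebraic. Suppose that $k$ contains a finite extension $k_1\neq k_0$, and let $\tau_1\neq\tau_2$ be two $k_0$-embeddings of $k_1$ in an algebraic closure. Then $r(\tau_1t)=r(\tau_2t)$ for almost all $t\in k_1$. This is impossible, since the points $(\tau_1t,\tau_2t)$ are dense in the plane.
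\end{proof}

Let $k$, $G$, $K$ and $\rho$ be as in the Main Theorem, and put $F=k((t))$. Since $k$ is existentially closed in $F$, there is a $k$-embedding of $F$ into an ultrapower $k^*$ of $k$. Let $K^*$ and $\rho^*$ be the corresponding ultrapowers of $K$ and $\rho$. The field $K^*$ is algebraically closed, and $\rho^*$ restricts to a representation of $G(F)$ over $K^*$ that extends $\rho$. Condition (A) continues to hold over $F$. The congruence subgroups
$$
\Gamma_r=\ker\bigl(G(k[[t]])\to G(k[t]/(t^r))\bigr)
$$
form a basis of open subgroups of $G(F)$, and they are normalized by $G(k)$. So the local closure $H_1$ of $\rho^*\vert_{G(F)}$ is normalized by $\rho(G(k))$.

Suppose that $\rho^*=\sigma\circ f_*$ on $\Gamma_r$, with $r$ so large that $\rho^*(\Gamma_r)$ is dense in $H_1$. For $g\in G(k)$, the elements $\rho(g)$ and $\sigma f_*(g)$ induce the same conjugation on $\rho^*(\Gamma_r)$. Therefore
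\begin{equation}\label{E:chi}
\chi(g):=\sigma f_*(g)^{-1}\rho(g)\quad\text{centralizes } H_1.
\end{equation}

\vskip1mm
\noindent{\it Proof of part {\rm (1)} of the Main Theorem.} By \L o\'s's theorem, $\rho^*$ takes values in $H(K^*)$ and has central kernel. So $H_1$ is an infinite normal subgroup of $H_{K^*}$, that is, $H_1=H_{K^*}$. Theorem \ref{T:hens}(1) gives an embedding $f\colon F\to K^*$ and a central isogeny $\sigma$. Since $H$ is adjoint, \eqref{E:chi} shows that $\rho=\sigma\circ f_*$ on $G(k)$.

A central isogeny preserves the character of the adjoint representation. Hence $f(\tr\Ad g)=\tr\Ad\rho(g)\in K$ for all $g\in G(k)$, and $f(k)\subset K$ by Lemma \ref{L:trace}. Finally, $\sigma$ sends the dense set $f_*(G(k))$ of $K$-points to $K$-points, so it is defined over $K$. \hfill$\Box$

\vskip2mm
\noindent{\it Proof of part {\rm (2)} of the Main Theorem.} Let $H$ be the closure of $\rho(G(k))$, so that $\rho^*$ takes values in $H(K^*)$. Theorem \ref{T:hens}(2) gives a finite-dimensional $K^*$-algebra $B^*$, a homomorphism $f\colon F\to B^*$ and a morphism $\sigma$ with $\sigma(G(B^*))=H_1$. Every ideal of the Lie algebra $\g\otimes_kB^*$ has the form $\g\otimes\mathfrak a$ for an ideal $\mathfrak a\subset B^*$. Factoring out the ideal that corresponds to $\ker d\sigma$, we may assume that $\sigma$ is an isogeny onto $H_1$. In particular, $H_1$ is connected and perfect, and has finite center. By \eqref{E:chi}, $\chi$ is a homomorphism that commutes with the image of $\sigma$. It remains to descend to $K$ and to examine the kernel of $\chi$.

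\vskip1mm
{\it The group $H_1$ is defined over $K$.} Let $R$ be the radical of $H^\circ$. Since $H_1$ is normal, $H_1R/R$ is a product of almost simple factors of $H^\circ/R$. So $H_1R$ is defined over $K$. Since $H_1$ is perfect, it is the last term of the derived series of $H_1R$.

\vskip1mm
{\it The algebra and $f$ are defined over $K$.} Let $\mathfrak h$ be the Lie algebra of $H_1$ over $K$, and let $B$ be the algebra of endomorphisms of $\mathfrak h$ that commute with $\Ad H_1$. We use $d\sigma$ to identify $\mathfrak h\otimes_KK^*$ with $\g\otimes_kB^*$. The commutant of the adjoint action on the latter is $B^*$, so $B^*=B\otimes_KK^*$. In particular, $\mathfrak h$ is a projective $B$-module.

For $g\in G(k)$, the operator $\Ad\rho(g)$ preserves $\mathfrak h$. By \eqref{E:chi}, it acts on $\g\otimes_kB^*$ as $\Ad g\otimes1$. So its trace over $B$ is $f(\tr\Ad g)$, and this element lies in $B$. The elements of $k$ that $f$ sends into $B$ form a subfield. By Lemma \ref{L:trace}, $f(k)\subset B$.

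\vskip1mm
{\it The morphism $\sigma$ is defined over $K$.} Let $C$ be the centralizer of $H_1$ in $H$. By \eqref{E:chi}, the closed subgroup $H_1C$ contains $\rho(G(k))$, so it equals $H$. Hence $H_1\to H/C$ is a central isogeny. Its composition $\bar\sigma$ with $\sigma$ is an isogeny that sends $f_*(g)$ to $\rho(g)C$ for $g\in G(k)$. It follows that $f_*(G(k))$ is dense in $G(B)$, and then that $\bar\sigma$ is defined over $K$. Since $G(B)$ is connected, $\sigma$ is the unique lift of $\bar\sigma$ to $H_1$, so it is defined over $K$ as well. Thus $\chi$ takes values in $GL_n(K)$.

The closure of $f(k)$ is its $K$-span, which is a subalgebra $B'$ of $B$. As $f_*(G(k))\subset G(B')$, we have $B'=B$.

\vskip1mm
{\it The kernel of $\chi$ is dense.} Let $\Delta$ be the kernel of the homomorphism $G(k)\to H/H_1$ induced by $\rho$. The ultrapower of this homomorphism is trivial on $\Gamma_r$, which contains noncentral elements. By \L o\'s's theorem, $\Delta$ is noncentral. The closure of a noncentral normal subgroup of $G(k)$ is a noncentral normal subgroup of $G$, so $\Delta$ is dense. Now $\chi(\Delta)$ lies in the finite group $H_1\cap C$. Hence $\ker\chi$ contains a subgroup of finite index in $\Delta$, and is therefore dense. \hfill$\Box$

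\section{Condition (A) and applications}\label{S:A}

\begin{prop}\label{P:A}
Let $G$ be an absolutely almost simple simply connected group over an infinite field $k$ of characteristic $\neq2,3$. Then {\rm (A)} holds in each of the following cases:

\vskip1mm
\noindent{\rm (i)} $G$ is isotropic, or of inner type $A_{m-1}$ with $m\in k^\times$;

\noindent{\rm (ii)} $G$ is the spinor group of a quadratic form, or is of type $B_n$, $C_n$ or $G_2$;

\noindent{\rm (iii)} $G$ is the special unitary group of a hermitian form of rank $\geq2$ over a division algebra with an involution of the second kind;

\noindent{\rm (iv)} some maximal $k$-torus of $G$ splits over a Galois extension whose degree is a power of a prime $\ell\neq\chr k$.
\end{prop}
\begin{proof}
Suppose that $G$ has a semisimple $k$-subgroup whose absolutely simple factors are of type $A_{m-1}$, with $m\in k^\times$, and are of inner type over their fields of definition. Then any $k$-simple factor of its simply connected cover gives (A). The inner type condition is automatic for $m=2$.

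(i) An isotropic group contains a nontrivial split semisimple subgroup (\cite{BT1}, 7.2), hence one of type $A_1$. The other case is the definition.

(ii) A spinor group contains the spinor group of a ternary subform; this includes type $B_n$. In type $C_n$, the long roots of any maximal $k$-torus form a Galois-stable closed subsystem of type $nA_1$. In type $G_2$, a quaternion subalgebra $Q$ of the octonion algebra gives a subgroup $SL_1(Q)$.

(iii) We may assume that the form has rank $2$. Let $p$ be the orthogonal projection onto an anisotropic line, and let $p'$ be a conjugate of $p$ by a $k$-point of $G$ in general position. Over an algebraic closure, $p$ and $p'$ are two idempotents of rank $d$ in $M_{2d}$ in general position. So $(p-p')^2$ is semisimple, with $d$ eigenvalues of multiplicity $2$. This element is hermitian, and the derived group of its centralizer is a $k$-subgroup of type $dA_1$.

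(iv) Let $\Sigma$ be the root system of the torus. The Galois group acts through a subgroup of a Sylow $\ell$-subgroup $P$ of $\Aut\Sigma$. If $P$ is trivial, then $G$ is split. Otherwise, it is enough to find a nonempty $P$-stable closed subsystem whose components are of type $A_{\ell-1}$. Indeed, the corresponding subgroup is defined over $k$, and for odd $\ell$ its factors are of inner type because $P$ has odd order.

For $\ell=2$, take the long roots whose reflections lie in $P$. There are such roots by Sylow's theorem. Any two of them are proportional or orthogonal, since otherwise the product of their reflections would have order $3$. The sum of two orthogonal long roots is not a root, so this subsystem is closed.

For odd $\ell$, it suffices to exhibit a subsystem of the required type whose stabilizer in $\Aut\Sigma$ has index prime to $\ell$. In the classical types, apart from $D_4$ with $\ell=3$, the group $\Aut\Sigma$ has a Sylow $\ell$-subgroup that permutes the standard coordinates. We take the roots $\varepsilon_i-\varepsilon_j$ within a maximal collection of disjoint blocks of $\ell$ coordinates. The remaining cases are listed below, together with a subgroup of the stabilizer that has index prime to $\ell$.
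$$
\begin{array}{c|c|c|c}
\Sigma&\ell&\text{subsystem}&\text{subgroup}\\ \hline
G_2&3&\text{long }A_2&W(A_2)\\
D_4,\ F_4&3&\text{long }A_2&W(A_2)\times W(\tilde A_2)\subset W(F_4)\\
E_6,\ E_7&3&3A_2&S_3\wr S_3\subset W(E_6)\\
E_8&3&A_2&W(A_2)\times W(E_6)\\
E_6,\ E_7&5&A_4&W(A_4)\\
E_8&5&2A_4&W(2A_4)\\
E_7,\ E_8&7&A_6&W(A_6)
\end{array}
$$
Here $\tilde A_2$ is the short root subsystem of $F_4$ orthogonal to the long $A_2$, and we use the fact that $\Aut D_4=W(F_4)$.
\end{proof}

\noindent{\it Proof of Corollaries {\rm A} and {\rm B}.} A field as in Corollary A is large, and Proposition \ref{P:A}(iv) applies to every $G$ over it. Over a $p$-adic field, $G$ is either isotropic or of inner type $A$, by a theorem of Kneser (\cite{PR}, Theorem 6.5). So Corollary B follows from Proposition \ref{P:A}(i) and Theorem \ref{T:hens}(2). \hfill$\Box$

\vskip2mm
As in the isotropic case, the description of homomorphisms solves the isomorphism problem. No condition beyond infiniteness is needed on the second field, and (A) is not needed for the second group.

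\begin{cor}
Let $k$ and $G$ be as in the Main Theorem, and let $G'$ be an absolutely almost simple simply connected group over an arbitrary infinite field $k'$. Then every abstract isomorphism $\eta\colon G(k)\to G'(k')$ has the form
$$\eta(g)=\sigma(f_*(g))\,\zeta(g),$$
where $f\colon k\to k'$ is a field isomorphism, $\sigma\colon G\times_{k,f}k'\to G'$ is a $k'$-isomorphism, and $\zeta$ is a homomorphism to the center of $G'(k')$.
\end{cor}
\begin{proof}
Let $K$ be an algebraic closure of $k'$. Compose $\eta$ with the map to the adjoint group of $G'$, and apply part (1) of the Main Theorem. We obtain an embedding $f\colon k\to K$ and a central isogeny, and $f(\tr\Ad g)=\tr\Ad\eta(g)$ for all $g\in G(k)$. By Lemma \ref{L:trace}, applied to both groups, $f(k)=k'$. The isogeny sends a dense set of $k'$-points to $k'$-points, so it is defined over $k'$. It lifts to a $k'$-isomorphism $\sigma$ of the simply connected groups, and $\eta$ differs from $\sigma\circ f_*$ by a central homomorphism.
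\end{proof}

\begin{rem}\label{R:limits}
Two restrictions remain. First, (A) is used only to produce one curve through the identity along which $\rho$ is algebraic over a ring homomorphism. We do not know how to find such a curve in the special unitary group of a division algebra, or in those forms of types $D_n$, $F_4$, $E_6$, $E_7$ and $E_8$ that fail (A). The extreme examples are Tits's groups of type $E_8$ whose only proper nontrivial connected subgroups are maximal tori (see \cite{GG}).

Second, largeness is what allows us to pass from curves to the whole group, and our method says nothing further about $\chi$. These two points are related. If $G$ is anisotropic over an arbitrary field $k_0$, then $G(k_0((t)))=G(k_0[[t]])$ maps onto $G(k_0)$. So a description of all possible $\chi$ over large fields would include a solution of the problem over all fields.
\end{rem}

\end{document}
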